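\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\title[Reducibility and point spectrum]{$L^2$-reducibility and point spectrum for quasiperiodic operators: an exact criterion}
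\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for almost every phase, the pure point subspace of the Aubry dual of a multi-frequency quasiperiodic Schr\"odinger operator is exactly the spectral subspace of the energies at which the Schr\"odinger cocycle is $L^2$-reducible. The potential is any bounded measurable function, and there is no condition on the constant matrix or on the rotation number. The implication from reducibility to pure point spectrum is proved for finite-range operators, whose cocycles have arbitrary even dimension, and only the center of the cocycle has to be reduced. As an application, the almost Mathieu operator with coupling $\lambda>1$ has pure point spectrum for almost every phase if $\sum_n (q_{n+1}/q_n)\lambda^{-q_n}<\infty$, and purely singular continuous spectrum for almost every phase otherwise. This determines the almost sure spectral type on the whole second transition line.
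\end{abstract}

\maketitle

\section{Introduction}

Aubry duality \cite{AA} connects two operator families built from a pair of real functions
$$
v(x)=\sum_{m\in\Z^d}\hat v_m e^{2\pi i m\cdot x},\qquad W(\theta)=\sum_{k\in\Z}w_ke^{2\pi i k\theta}.
$$
The first acts in $l^2(\Z)$ and the second in $l^2(\Z^d)$:
\beq\label{H}
(H(x)\psi)_n=\sum_{k\in\Z}w_k\psi_{n+k}+v(x+n\alpha)\psi_n,
\eeq
\beq\label{dual}
(\wt H(\theta)u)_m=\sum_{m'\in\Z^d}\hat v_{m'}u_{m-m'}+W(\theta+m\cdot\alpha)u_m.
\eeq
For $W(\theta)=2\cos2\pi\theta$, \eqref{H} is a Schr\"odinger operator. If the cocycle of $H$ at some energy is conjugate to a constant rotation, then $H$ has Bloch waves at that energy, and their Fourier coefficients are eigenvectors of $\wt H$. The difficulty is to decide whether the eigenvectors obtained in this way are complete.

Avila, You and Zhou \cite{AYZ} proved completeness for the almost Mathieu operator using quantitative information on the eigenvectors. Jitomirskaya and Kachkovskiy \cite[Theorem 3.1]{JK} found a soft argument, valid for all Schr\"odinger operators with continuous $v$: if, for almost every $E$ with respect to the density of states, the cocycle is $L^2$-conjugate to the rotation \emph{by its own fibered rotation number} $\rho(E)$, then $\wt H(\theta)$ has pure point spectrum for almost every $\theta$. They call this hypothesis $L^2$-degree $0$ reducibility. Its role is that $\rho$ carries the density of states to Lebesgue measure, so that almost every phase receives an eigenvector.

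The method has since been extended to Jacobi matrices \cite{HJ}, to arithmetically specified phases \cite{GY}, and to cocycles with a two-dimensional center \cite{GJ}. The degree $0$ criterion itself continues to be applied in its original form, see \cite{WY}. These arguments rely on a rotation number to match phases with energies. When $W$ is a general trigonometric polynomial, a reduced cocycle has several rotation angles and no such matching is available. This obstacle is pointed out by Wang, You and Zhou \cite{WYZ}. They avoid it, at large coupling and Diophantine frequency, by taking completeness from Eliasson's KAM theory (see \cite{Eli}) and using reducibility only for the decay of eigenvectors. Localization for analytic $W$ in the perturbative regime is studied in \cite{CSZ,LWYZ}.

Here we prove completeness without any rotation number. For every trigonometric polynomial $W$ and every bounded measurable $v$, $L^2$-reducibility to \emph{any} constant matrix on a Borel set of energies implies that the dual spectrum on that set is almost surely pure point (Theorem \ref{main}). Jordan blocks are allowed, and the hyperbolic part of the cocycle need not be reduced. Where $H$ has purely absolutely continuous spectrum, a measurable conjugation is enough. In the Schr\"odinger case the condition becomes necessary as well as sufficient, and it identifies the pure point subspace of $\wt H(\theta)$ (Theorem \ref{exact}). The idea is to consider the joint distribution of phase and energy, and to disintegrate it over the energy rather than over the phase.

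An exact criterion can also be used to exclude point spectrum. Let $q_n$ be the continued fraction denominators of $\alpha$, and let $\beta=\limsup q_n^{-1}\ln q_{n+1}$. For almost every phase, the almost Mathieu operator has singular continuous spectrum if $1<\lambda<e^\beta$ and pure point spectrum if $\lambda>e^\beta$, see \cite{AYZ,JL}. On the transition line $\lambda=e^\beta$, Avila, Jitomirskaya and Zhou \cite{AJZ} constructed dense sets of frequencies of each type. We show that, for every irrational frequency and every $\lambda>1$, the almost sure spectral type is decided by the convergence of one explicit series (Theorem \ref{amo}).

\section{Preliminaries: cocycles, reducibility and duality}

We write $\T=\R/\Z$ and $\e(t)=e^{2\pi it}$. The numbers $1,\alpha_1,\ldots,\alpha_d$ are assumed rationally independent, and
$$
\Gamma=\Z+\alpha_1\Z+\ldots+\alpha_d\Z.
$$
The function $v\colon\T^d\to\R$ is bounded and Borel, and $W$ is real with $\sum_k|k||w_k|<\infty$. The matrix elements of an operator $T$ are $T_{nn'}=(T\delta_{n'},\delta_n)$. A self-adjoint operator $T$ is \emph{pure point on} a Borel set $S$ if the range of its spectral projection $\one_S(T)$ is spanned by eigenvectors. It is \emph{purely absolutely continuous on} $S$ if this range lies in the absolutely continuous subspace. The density of states measure is
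$$
N(\Delta)=\int_{\T^d}\one_\Delta(H(x))_{00}\,dx.
$$

Suppose that $W$ is a trigonometric polynomial of degree $\ell\ge1$, and put $\vec\psi_n=(\psi_{n+\ell-1},\ldots,\psi_{n-\ell})^T$. Solving the equation $(H(x)-E)\psi=h$ for $\psi_{n+\ell}$, we can rewrite it as
\beq\label{cocycle}
\vec\psi_{n+1}=A_E(x+n\alpha)\vec\psi_n+(w_\ell^{-1}h_n,0,\ldots,0)^T,
\eeq
where $A_E(x)\in\GL(2\ell,\CC)$ is a companion matrix. For $W=2\cos2\pi\theta$ this gives the Schr\"odinger cocycle
$$
A_E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
$$

We call $(\alpha,A_E)$ \emph{measurably reducible} if $B(x+\alpha)A_E(x)B(x)^{-1}$ is almost everywhere constant for some measurable $B\colon\T^d\to\GL(2\ell,\CC)$. We call it \emph{partially measurably reducible} if, for some such $B$ and almost every $x$,
\beq\label{red}
B(x+\alpha)A_E(x)B(x)^{-1}=D(x):=D_s(x)\oplus A_\star\oplus D_u(x),
\eeq
where $A_\star$ is constant with all eigenvalues on the unit circle, and $\|D_s(x)\|\le\kappa$, $\|D_u(x)^{-1}\|\le\kappa$ for a constant $\kappa<1$. The sizes of the blocks do not depend on $x$, and any of them may be zero. Every constant invertible matrix is similar to one of this form, so the second property is weaker than the first. If both $B$ and $B^{-1}$ have entries in $L^2(\T^d)$, we speak of \emph{$L^2$-reducibility} and \emph{partial $L^2$-reducibility}. In particular, the $L^2$-degree $0$ reducible cocycles of \cite{JK} are $L^2$-reducible. We never assume any regularity of $B$ in $E$.

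We identify $l^2(\Z^d)$ with $L^2(\T^d)$ by Fourier series, so that
$$
(\wt H(\theta)f)(x)=\sum_kw_k\e(k\theta)f(x+k\alpha)+v(x)f(x).
$$
A sequence of the form $\psi_n=\e(n\theta)f(x+n\alpha)$ satisfies
\beq\label{bloch}
(H(x)\psi)_n=\e(n\theta)(\wt H(\theta)f)(x+n\alpha).
\eeq
If it solves $H(x)\psi=E\psi$, it is called a \emph{Bloch wave}. A translation of $\Z^d$ intertwines $\wt H(\theta)$ with $\wt H(\theta+m\cdot\alpha)$ and takes $\delta_m$ to $\delta_0$. Likewise, $g(H(x+\alpha))_{nn'}=g(H(x))_{n+1,n'+1}$ for bounded Borel $g$. We refer to both properties as covariance.

Let $\wt\sigma_\theta$ be the spectral measure of $\wt H(\theta)$ and $\delta_0$, and define a probability measure on $\T\times\R$ by
$$
\mu(d\theta,dE)=\wt\sigma_\theta(dE)\,d\theta.
$$
We use duality (compare \cite{GJLS}) in the following form.

\begin{prop}\label{duality}
For every bounded Borel function $g$ and every $n\in\Z$,
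$$
\int_{\T\times\R}g(E)\e(n\theta)\,d\mu=\int_{\T^d}g(H(x))_{n0}\,dx.
$$
In particular, if $N(\Delta)=0$, then $\one_\Delta(\wt H(\theta))=0$ for almost every $\theta$.
\end{prop}

\begin{proof}
It suffices to consider polynomials $g$. Iterating \eqref{bloch} from $f=1$ gives $(g(\wt H(\theta))1)(x)=\sum_kg(H(x))_{0k}\e(k\theta)$. Multiply by $\e(n\theta)$, integrate in $x$ and $\theta$, and use covariance. The last claim follows from the case $n=0$ and covariance.
\end{proof}

By \emph{recurrence} we mean the following consequence of Poincar\'e's theorem: if $g$ is a finite measurable function, then, for almost every $x$, $g(x+n\alpha)$ is bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$. We also need two standard facts.

\begin{prop}\label{facts}
\begin{enumerate}[\rm(i)]
\item If a measurable function $g$, not almost everywhere zero, satisfies $g(x+\alpha)=\zeta g(x)$, then $\zeta=\e(m\cdot\alpha)$ and $g(x)=c\,\e(m\cdot x)$ for some $m\in\Z^d$, $c\in\CC$.
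\item Let $A\in\GL(r,\CC)$. If $A^nc$ is bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$, then $c$ is a linear combination of eigenvectors of $A$ with unimodular eigenvalues.
\end{enumerate}
\end{prop}

\begin{proof}
In (i), $|g|$ and $|\zeta||g|$ have the same distribution, so $|\zeta|=1$. Then $|g|$ is constant by ergodicity, and one compares Fourier coefficients. Part (ii) is read off from the Jordan form.
\end{proof}

\section{Point spectrum by duality}

The first theorem gives completeness.

\begin{theorem}\label{main}
Let $W$ be a non-constant real trigonometric polynomial, let $v$ be a bounded real Borel function, and let $S\subset\R$ be a Borel set. Each of the following statements implies the next.
\begin{enumerate}[\rm(a)]
\item For $N$-almost every $E\in S$, the cocycle $(\alpha,A_E)$ is partially $L^2$-reducible.
\item For almost every $x$, the operator $H(x)$ is purely absolutely continuous on $S$, and for $N$-almost every $E\in S$ the cocycle $(\alpha,A_E)$ is partially measurably reducible.
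\item For almost every $\theta$, the operator $\wt H(\theta)$ is pure point on $S$.
\end{enumerate}
\end{theorem}

Theorem 3.1 of \cite{JK} is the case of (a)$\Rightarrow$(c) in which $W=2\cos2\pi\theta$, $v$ is continuous, $S=\R$, and $D=\mathrm{diag}(\e(\rho(E)),\e(-\rho(E)))$. For this $W$, our hypothesis cannot be weakened.

\begin{theorem}\label{exact}
Let $W=2\cos2\pi\theta$, let $v$ be a bounded real Borel function, and let $\mathcal R$ be the set of $E\in\R$ for which $(\alpha,A_E)$ is $L^2$-reducible. Then $\mathcal R$ is universally measurable and, for almost every $\theta$, the projection onto the pure point subspace of $\wt H(\theta)$ equals $\one_{\mathcal R}(\wt H(\theta))$. Each of {\rm(a), (b), (c)} is equivalent to $N(S\setminus\mathcal R)=0$.
\end{theorem}

Regularity of the conjugation passes to the eigenvectors by the argument of \cite[Proposition 2.1]{WYZ}.

\begin{cor}\label{AL}
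Suppose that {\rm(a)} holds with real analytic conjugations $B\colon\T^d\to\GL(2\ell,\CC)$. Then, for almost every $\theta$, the range of $\one_S(\wt H(\theta))$ has an orthonormal basis of exponentially decaying eigenvectors.
\end{cor}

\begin{proof}
By Proposition \ref{duality}, for almost every $\theta$ an analytic $B$ exists at every eigenvalue $E\in S$ of $\wt H(\theta)$. Let $f$ be an eigenfunction, $\psi$ its Bloch wave, and $y(x)=B(x)\vec\psi_0(x)$. Then $\e(\theta)y(x+\alpha)=D(x)y(x)$. By recurrence, the stable and unstable components of $y$ vanish. By recurrence and Proposition \ref{facts}, the central component is a trigonometric polynomial. Hence $f$, which is a coordinate of $B^{-1}y$, is analytic. Completeness is Theorem \ref{main}.
\end{proof}

We now turn to the almost Mathieu operator
$$
(M_{\lambda,\alpha,\theta}u)_m=u_{m+1}+u_{m-1}+2\lambda\cos2\pi(\theta+m\alpha)u_m.
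$$

\begin{theorem}\label{amo}
Let $\lambda>1$, and let $\alpha$ be irrational, with continued fraction denominators $q_n$. If the series
\beq\label{series}
\sum_n\frac{q_{n+1}}{q_n}\,\lambda^{-q_n}
\eeq
converges, then $M_{\lambda,\alpha,\theta}$ has pure point spectrum for almost every $\theta$. If it diverges, then $M_{\lambda,\alpha,\theta}$ has purely singular continuous spectrum for almost every $\theta$.
\end{theorem}

\begin{remark}
For $\lambda\ne e^\beta$, Theorem \ref{amo} is contained in \cite{AYZ}. The new case is $\lambda=e^\beta$, where the examples of \cite{AJZ} are replaced by a classification. For instance, let the partial quotients of $\alpha$ be $a_{n+1}=\lceil n^{-s}\lambda^{q_n}\rceil$. Then $\lambda=e^\beta$ for every $s$, and the spectrum is almost surely pure point for $s>1$ and singular continuous for $s\le1$.
\end{remark}

\begin{remark}
For Diophantine $\alpha$ and small analytic $v$, the hypothesis of Corollary \ref{AL} is verified in \cite{WXYZ} (see \cite[Section 3]{WYZ}). One thus recovers the localization theorem of \cite{WYZ}, with completeness supplied by Theorem \ref{main}. The corollary itself requires neither smallness nor an arithmetic condition.
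\end{remark}

\begin{remark}
We do not prove a converse to Theorem \ref{main} for $\ell\ge2$, and we do not describe the exceptional phases. We also do not decide whether the angle of an $L^2$-reduced Schr\"odinger cocycle must lie in $\pm\rho(E)+\Gamma$ for almost every $E$. The proofs do not need this information.
\end{remark}

Section \ref{sec:many} contains the completeness argument. Theorems \ref{main} and \ref{exact} are proved in Section \ref{sec:main}, and Theorem \ref{amo} in Section \ref{sec:amo}.

\section{Operator families with many Bloch waves}\label{sec:many}

In this section $W$ need not be a polynomial, and no cocycle is used. We say that $\{H(x)\}$ has \emph{many Bloch waves at the energy $E$} if there are $r\ge0$, a matrix $A\in\GL(r,\CC)$, and a measurable function $F$ on $\T^d$ with values in row vectors of length $r$, with the following property. For almost every $x$, each solution of $H(x)\psi=E\psi$ with $\psi_n=O(1+|n|)$ has the form
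\beq\label{many}
\psi_n=F(x+n\alpha)A^nc
\eeq
for exactly one $c\in\CC^r$. No integrability of $F$ is required.

\begin{theorem}\label{abstract}
Let $S$ be a Borel set. Suppose that $H(x)$ is purely absolutely continuous on $S$ for almost every $x$, and that $\{H(x)\}$ has many Bloch waves at $N$-almost every $E\in S$. Then $\wt H(\theta)$ is pure point on $S$ for almost every $\theta$.
\end{theorem}

\begin{proof}
Let
$$
\mathcal G=\{(\theta,E)\colon E\text{ is an eigenvalue of }\wt H(\theta)\}.
$$
For $m\in\Z^d$ and $j\ge1$, consider the pairs $(\theta,E)$ for which $\wt H(\theta)u=Eu$ has a solution with $\|u\|\le1$ and $|u_m|\ge1/j$. They form a closed set, by weak compactness of the unit ball and norm continuity of $\wt H(\cdot)$. Hence $\mathcal G$ is Borel. We will prove that
\beq\label{goal}
\mu((\T\times S)\setminus\mathcal G)=0.
\eeq
This means that, for almost every $\theta$, the restriction of $\wt\sigma_\theta$ to $S$ is carried by the eigenvalues of $\wt H(\theta)$. By covariance the same then holds for the spectral measures of all $\delta_m$, which is the claim.

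\smallskip
\emph{Step 1: the spectral density.} The complex measures $\one_{dE}(H(x))_{nn'}\,dx$ on $\T^d\times S$ are absolutely continuous with respect to $dx\,dE$. Let $K_{nn'}(x,E)$ be their densities; each has $L^1$ norm at most $1$. For almost every $(x,E)$, the matrix $K$ is positive semidefinite, and
\begin{gather}
K_{nn'}(x+\alpha,E)=K_{n+1,n'+1}(x,E),\label{Kcov}\\
\sum_kw_kK_{n+k,n'}(x,E)+(v(x+n\alpha)-E)K_{nn'}(x,E)=0.\label{Keq}
\end{gather}
Indeed, these properties amount to countably many relations between the corresponding measures. The density of $N$ on $S$ is $\int K_{00}(x,E)\,dx$, and $K(\cdot,E)=0$ where it vanishes.

Fix $E$ such that these properties hold for almost every $x$, the density of $N$ is finite, and there are many Bloch waves. We drop $E$ from the notation. By \eqref{Kcov}, the function $\sum_n(1+n^2)^{-1}K_{nn}(x)$ is integrable, so $K_{nn}(x)=O(1+n^2)$ for almost every $x$. Since $|K_{nn'}|^2\le K_{nn}K_{n'n'}$, every column of $K(x)$ is a solution of at most linear growth, and so has the form \eqref{many}.

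\smallskip
\emph{Step 2: $K$ is a finite sum of products of Bloch waves.} Let $\Phi(x)$ be the $\Z\times r$ matrix with rows $\Phi_n(x)=F(x+n\alpha)A^n$. It has rank $r$, by the uniqueness in \eqref{many}. Choose, measurably in $x$, a set $I$ of $r$ rows such that the submatrix $\Phi_I$ is invertible. As $K$ is Hermitian and its columns lie in the range of $\Phi$,
$$
K(x)=\Phi(x)C(x)\Phi(x)^*,\qquad C=\Phi_I^{-1}K_{II}(\Phi_I^{-1})^*\ge0,
$$
and the first identity determines $C$ uniquely. We have $\Phi_n(x+\alpha)=\Phi_{n+1}(x)A^{-1}$. Therefore \eqref{Kcov} gives
$$
C(x+\alpha)=AC(x)A^*.
$$
In particular, $\|A^nC(x)^{1/2}\|^2=\|C(x+n\alpha)\|$. By recurrence and Proposition \ref{facts}(ii), the range of $C(x)$ lies in the span of the eigenvectors of $A$ with unimodular eigenvalues. Take a basis $\{z_j\}$ of this span with $Az_j=\e(\theta_j)z_j$, and write $C(x)=\sum_{i,j}c_{ij}(x)z_iz_j^*$. Then
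$$
c_{ij}(x+\alpha)=\e(\theta_i-\theta_j)c_{ij}(x).
$$
Write $\theta_j=\vartheta_j+m_j\cdot\alpha$ modulo $1$, where any two of the $\vartheta_j$ are either equal or incongruent modulo $\Gamma$. By Proposition \ref{facts}(i),
$$
c_{ij}(x)=\gamma_{ij}\,\e((m_i-m_j)\cdot x),
$$
where $(\gamma_{ij})$ is a constant positive semidefinite matrix and $\gamma_{ij}=0$ unless $\vartheta_i=\vartheta_j$. Note also that
$$
\e(m_j\cdot x)\Phi_n(x)z_j=\e(n\vartheta_j)g_j(x+n\alpha),\qquad g_j(x):=\e(m_j\cdot x)F(x)z_j.
$$
Decompose each diagonal block of $(\gamma_{ij})$ into a sum of positive matrices of rank one. We obtain finitely many numbers $\tau_j$ and measurable functions $f_j$ such that
\beq\label{Ksum}
K_{nn'}(x)=\sum_j\psi^j_n\overline{\psi^j_{n'}},\qquad\psi^j_n=\e(n\tau_j)f_j(x+n\alpha).
\eeq
Since $\sum_j|f_j|^2=K_{00}$ is integrable, $f_j\in L^2(\T^d)$. Put $s_k=(H(x)-E)_{0k}$. By \eqref{Keq},
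$$
\sum_j\Big|\sum_ks_k\psi^j_k\Big|^2=\sum_{k'}\overline{s_{k'}}\sum_ks_kK_{kk'}=0;
$$
the sums converge absolutely because $\psi_k^j=O(1+|k|)$. Thus $\wt H(\tau_j)f_j=Ef_j$ for every $j$.

\smallskip
\emph{Step 3: disintegration of $\mu$ over the energy.} Let $\mu_E$ be the atomic measure on $\T$ obtained by placing the mass $|\hat f_j(m)|^2$ at $\tau_j+m\cdot\alpha$, for all $j$ and $m$. By Step 2 and covariance, it is carried by $\{\theta\colon(\theta,E)\in\mathcal G\}$. By \eqref{Ksum} and Parseval's identity,
\beq\label{muE}
\int_\T\e(n\theta)\,d\mu_E(\theta)=\int_{\T^d}K_{n0}(x,E)\,dx.
\eeq
Put $\mu_E=0$ where the density of $N$ vanishes. Then $\mu_E$ is defined, and \eqref{muE} holds, for Lebesgue almost every $E\in S$. The right side of \eqref{muE} is measurable in $E$, so $\mu_E(d\theta)\,dE$ is a well-defined finite measure on $\T\times S$. By Proposition \ref{duality}, it has the same integrals of the functions $g(E)\e(n\theta)$ as the restriction of $\mu$ to $\T\times S$. The two measures therefore coincide, and \eqref{goal} follows.
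\end{proof}

\section{Proof of Theorems \ref{main} and \ref{exact}}\label{sec:main}

Suppose that \eqref{red} holds at some energy $E$. Constants denoted by $C$ may depend on $E$ and on the reduction, but not on $x$, $\eps$, or the intervals that appear below. Put
$$
\omega(x)=\|B(x)\|+\|B(x)^{-1}\|+\|B(x+\alpha)\|\ge1,\qquad\omega_n=\omega(x+n\alpha).
$$
If $(H(x)-E)\psi=h$, then by \eqref{cocycle} the vectors $y_n=B(x+n\alpha)\vec\psi_n$ satisfy
\beq\label{y}
y_{n+1}=D(x+n\alpha)y_n+b_nh_n,\qquad\psi_n=a(x+n\alpha)y_n.
\eeq
Here $a(x)$ is a fixed row of $B(x)^{-1}$, so that $|a(x)|\le\omega(x)$, and the vectors $b_n$ do not depend on $\psi$ and satisfy $|b_n|\le C\omega_n$. We write $y=(y^s,y^c,y^u)$ according to the blocks of $D$, and let $F(x)$ be the central part of the row $a(x)$. For each $c$, the sequence $F(x+n\alpha)A_\star^nc$ is the solution of $H(x)\psi=E\psi$ with $y_0=(0,c,0)$. It vanishes identically only if $c=0$.

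\begin{proof}[Proof of Theorem \ref{main}, {\rm(b)}$\Rightarrow${\rm(c)}]
Let $\psi$ be a solution of at most linear growth. By recurrence, $y_n=O(|n|)$ along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$. On the other hand, $|y_n^u|\ge\kappa^{-n}|y_0^u|$ and $|y_{-n}^s|\ge\kappa^{-n}|y_0^s|$ for $n\ge0$. Hence $y_0^u=0$ and $y_0^s=0$. So $\{H(x)\}$ has many Bloch waves at $E$, and Theorem \ref{abstract} applies.
\end{proof}

For (a)$\Rightarrow$(b) we have to exclude singular spectrum of $H(x)$. This needs an argument: the conjugation is defined only for almost every $x$ at each energy, and a singular spectral measure could be concentrated on the exceptional pairs $(x,E)$.

From now on $\omega\in L^2$. Let $p$ be the size of the largest Jordan block of $A_\star$, with $p=1$ if $A_\star$ is absent. Thus $\|A_\star^n\|\le C(1+|n|)^{p-1}$ for $n\in\Z$. For $0<\eps<1$ and a finite interval $I\subset\Z$, put
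$$
\Delta_\eps=[E-\eps,E+\eps],\qquad P=P(x)=\one_{\Delta_\eps}(H(x)),\qquad Q(I)=\sum_{n\in I}\omega_n^2.
$$
The next lemma counts states by means of a partition adapted to the weight, in the spirit of \cite{BS}.

\begin{lemma}\label{count}
For almost every $x$ and every finite interval $I$,
\beq\label{trace}
\sum_{n\in I}P_{nn}\le C\big(1+\eps^{1/p}Q(I)\big).
\eeq
Consequently, $N(\Delta_\eps)\le C\eps^{1/p}$.
\end{lemma}

\begin{proof}
Let $\psi\in l^2(\Z)$ and $h=(H(x)-E)\psi$. Solve \eqref{y} on $I$ by variation of constants, starting from the left endpoint for $y^s,y^c$ and from the right endpoint for $y^u$. All the propagators involved have norm at most $C|I|^{p-1}$. The endpoint data range over a space of dimension $2\ell$. Hence there are a subspace $V_I\subset l^2(I)$ of dimension at most $2\ell$ and an operator $G_I$ in $l^2(I)$, both independent of $\psi$, such that
$$
\one_I\psi-G_I\one_Ih\in V_I,\qquad|(G_I)_{nk}|\le C|I|^{p-1}\omega_n\omega_k.
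$$
Since $|I|\le Q(I)$, we have $\|G_I\|\le C_0Q(I)^p$. Let $\Pi$ be the orthogonal projection onto $V_I$. Then
$$
\one_IP=\Pi\one_IP+(1-\Pi)G_I\,\one_IP\,(H(x)-E)P.
$$
Taking Hilbert--Schmidt norms, we get
$$
\|\one_IP\|_{HS}\le\sqrt{2\ell}+\eps\,C_0Q(I)^p\,\|\one_IP\|_{HS}.
$$
So, if $Q(I)\le M:=(2C_0\eps)^{-1/p}$, then $\sum_{n\in I}P_{nn}=\|\one_IP\|_{HS}^2\le8\ell$. The same bound is trivial if $I$ is a single point.

Partition an arbitrary $I$ from left to right. At each step take the longest interval with $Q\le M$, or a single point if there is no such interval. The union of two consecutive pieces has $Q>M$, so there are at most $1+2Q(I)/M$ pieces. This proves \eqref{trace}. Finally, integrate \eqref{trace} in $x$, divide by $|I|$, and let $|I|\to\infty$.
\end{proof}

A Sard-type argument now shows that Jordan blocks can be ignored.

\begin{lemma}\label{jordan}
For each $p\ge2$, the set $\mathcal J_p$ of energies admitting a partial $L^2$-reduction with this value of $p$ has outer $N$-measure zero.
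\end{lemma}

\begin{proof}
Let $E\in\mathcal J_p$. On the subspace of a Jordan block of size $p$ we can write $A_\star=\e(\theta)\exp(2\pi iX)$, where $\theta\in[0,1)$ and $X^p=0\ne X^{p-1}$. For $c$ in this subspace, $F(x+n\alpha)A_\star^nc$ is a solution. The equation at $n=0$ reads
$$
\sum_{j=0}^{p-1}\frac1{j!}\wt H^{(j)}(\theta)(FX^jc)=E\,Fc,
$$
where $\wt H^{(j)}$ is the $j$-th derivative in $\theta$. Choose $c$ with $X^{p-1}c\ne0$, and let $f_i=FX^{p-1-i}c\in L^2(\T^d)$ for $0\le i<p$. Then $f_0\ne0$, because $\e(n\theta)f_0(x+n\alpha)$ is a nonzero solution. We normalize $\|f_0\|=1$. Applying the last identity to $X^{p-1-i}c$, we find
$$
\sum_{j=0}^i\frac1{j!}\wt H^{(j)}(\theta)f_{i-j}=Ef_i,\qquad0\le i<p.
$$
Put $f(t)=\sum_{i<p}t^if_i$. By Taylor's formula and Lemma \ref{count}, there is an integer $R\ge1$ such that, for $|t|\le1$ and all $\eps>0$,
\beq\label{R}
\begin{gathered}
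\|(\wt H(\theta+t)-E)f(t)\|\le R|t|^p,\qquad\|f(t)-f_0\|\le R|t|,\\
N([E-\eps,E+\eps])\le R\eps^{1/p}.
\end{gathered}
\eeq

Make these choices for each $E\in\mathcal J_p$. Since $L^2(\T^d)$ is separable, $\mathcal J_p$ is a countable union of sets $\mathcal J$, not necessarily measurable, on each of which $R$ is constant and the data of any two energies $E,E'$ satisfy
$$
|\theta-\theta'|\le\frac1{4R},\qquad\|f_0-f_0'\|\le\frac14.
$$
For such a pair, put $t=\theta'-\theta$. Then $|(f(t),f_0')|\ge1/2$. Since $\wt H(\theta')f_0'=E'f_0'$,
$$
(E'-E)(f(t),f_0')=((\wt H(\theta')-E)f(t),f_0'),
$$
and therefore $|E-E'|\le2R|\theta-\theta'|^p$. Thus, on $\mathcal J$, the energy is a function $\eta$ of the phase. It extends to the closure $\Theta\subset[0,1]$ of the set of phases, and
$$
|\eta(\theta)-\eta(\theta')|\le2R|\theta-\theta'|^p,\qquad\theta,\theta'\in\Theta.
$$

Extend $\eta$ affinely across the gaps of $\Theta$. The extension is Lipschitz and, as $p\ge2$, its derivative vanishes almost everywhere on $\Theta$. So the increment of $\eta$ between two points of $\Theta$ is the sum of its increments over the gaps between them. Each gap $G$ contributes at most $2R|G|^p$. Hence, for every interval $J$,
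$$
\diam\eta(\Theta\cap J)\le2R\,|J\setminus\Theta|^p.
$$
By the last inequality in \eqref{R}, the outer $N$-measure of $\mathcal J\cap\eta(\Theta\cap J)$ is at most $R(2R)^{1/p}|J\setminus\Theta|$. Divide $[0,1]$ into $k$ equal intervals, and sum over those that meet $\Theta$. The outer $N$-measure of $\mathcal J$ is then at most
$$
R(2R)^{1/p}\,\big|\{t\colon0<\mathrm{dist}(t,\Theta)\le1/k\}\big|,
$$
which tends to zero as $k\to\infty$.
\end{proof}

When $p=1$, the states with energy near $E$ cannot concentrate on a small set of $x$.

\begin{lemma}\label{unif}
If $p=1$, then for every bounded measurable $g\ge0$,
$$
\limsup_{\eps\to0}\frac1\eps\int_{\T^d}g(x)P(x)_{00}\,dx\le C\int_{\T^d}g(x)\omega(x)^2\,dx,
$$
with $C$ independent of $g$.
\end{lemma}

\begin{proof}
Let $L=\lceil1/\eps\rceil$ and $Q_L(x)=Q([-L,L])$. Take a unit vector $\psi$ in the range of $P$, so that $h=(H(x)-E)\psi$ has norm at most $\eps$. For $1\le n\le L$, solve \eqref{y} from $-n$ to $0$ for $y^s$, and from $n$ to $0$ for $y^c,y^u$. The propagators are uniformly bounded, so
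$$
|y_0|\le C\Big(\omega_n|\vec\psi_n|+\omega_{-n}|\vec\psi_{-n}|+\sum_{|k|\le L}\omega_k|h_k|\Big).
$$
Average over $n$ and apply the Cauchy--Schwarz inequality, using $\sum_n|\vec\psi_n|^2=2\ell$. This gives $|y_0|\le C\eps Q_L^{1/2}$. Since $|\psi_0|\le\omega(x)|y_0|$ and $P_{00}$ is the supremum of $|\psi_0|^2$ over all such $\psi$,
$$
P(x)_{00}\le C\eps^2\omega(x)^2Q_L(x).
$$
Let
$$
Z=\{x\colon Q_L(x)>5L\|\omega\|_2^2\},\qquad Z'=\{x\colon Q_{2L}(x)>5L\|\omega\|_2^2\}.
$$
Outside $Z$ we have $P_{00}\le C\eps\omega^2$. It remains to prove that $\int_ZP_{00}\,dx=o(\eps)$.

By the ergodic theorem, $Q_{2L}/L\to4\|\omega\|_2^2$ in $L^1$. Hence $|Z'|\to0$ and $\eps\int_{Z'}Q_{2L}\,dx\to0$. If $x+n\alpha\in Z$ for some $|n|\le L$, then $x\in Z'$. Therefore, by covariance and \eqref{trace},
\begin{align*}
\int_ZP_{00}\,dx&=\frac1{2L+1}\int_{\T^d}\sum_{|n|\le L}\one_Z(x+n\alpha)P(x)_{nn}\,dx\\
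&\le C\eps\int_{Z'}(1+\eps Q_L)\,dx=o(\eps).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(a)}$\Rightarrow${\rm(b)}]
Disintegrate the measure $\Lambda=\one_{dE}(H(x))_{00}\,dx$ on $\T^d\times\R$ as $\Lambda_E(dx)\,N(dE)$. Fix a countable dense family of nonnegative continuous functions $g$ on $\T^d$. By the differentiation theorems for measures on $\R$, for $N$-almost every $E$ and all $g$ in this family,
$$
\liminf_{\eps\to0}\frac{N(\Delta_\eps)}\eps>0,\qquad\int g\,d\Lambda_E=\lim_{\eps\to0}\frac1{N(\Delta_\eps)}\int gP_{00}\,dx.
$$
By Lemma \ref{jordan}, $N$-almost every $E\in S$ has $p=1$. For these energies Lemma \ref{unif} gives $\Lambda_E\le C\omega^2dx$, so $\Lambda_E$ is absolutely continuous. Moreover, Lemma \ref{count} gives $N(\Delta_\eps)=O(\eps)$. The singular part of $N$ is carried by the set where $N(\Delta_\eps)/\eps\to\infty$, so $N$ is absolutely continuous on $S$.

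By Fubini's theorem, $\Lambda$ is absolutely continuous with respect to $dx\,dE$ on $\T^d\times S$. Disintegrating over $x$, we see that the spectral measure of $H(x)$ and $\delta_0$ is absolutely continuous on $S$ for almost every $x$. By covariance, the same holds for every $\delta_n$. The second assertion in (b) is immediate from (a).
\end{proof}

\begin{remark}
For Schr\"odinger cocycles that are $L^2$-conjugate to rotations, conclusions of the type (a)$\Rightarrow$(b) belong to Kotani theory, see \cite{DS,Kot}. The passage from dual point spectrum to absolute continuity is studied in \cite{GJLS,HJ}. We gave a direct argument in order to cover arbitrary $\ell$ and arbitrary constant matrices.
\end{remark}

\begin{proof}[Proof of Theorem \ref{exact}]
Consider the quadruples $(E,A,B,B')$, where $A$ is a constant matrix and $B,B'$ are $L^2$ matrix functions, such that $BB'=1$ and $B(x+\alpha)A_E(x)=AB(x)$ almost everywhere. They form a closed subset of a separable Banach space, and $\mathcal R$ is its projection to the first coordinate. So $\mathcal R$ is a Suslin set, and hence is universally measurable. Choose a Borel set $S_0\subset\mathcal R$ with $N(\mathcal R\setminus S_0)=0$. By Proposition \ref{duality} and Theorem \ref{main}, for almost every $\theta$ the projection $\one_{\mathcal R}(\wt H(\theta))$ equals $\one_{S_0}(\wt H(\theta))$, and its range is spanned by eigenvectors.

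For the opposite inclusion we recall a known argument (see \cite{AJM} and \cite[Remark 5.1]{JK}), which shows that all eigenvalues of $\wt H(\theta)$ lie in $\mathcal R$ if $2\theta\notin\Gamma$. Let $\wt H(\theta)f=Ef$ with $f\ne0$, and let $U(x)=(f(x),\e(-\theta)f(x-\alpha))^T$. Then $A_E(x)U(x)=\e(\theta)U(x+\alpha)$, so $U\ne0$ almost everywhere by ergodicity. Since $A_E$ is real, the matrix $V=(U,\overline U)$ satisfies
$$
A_E(x)V(x)=V(x+\alpha)\,\mathrm{diag}(\e(\theta),\e(-\theta)).
$$
Thus $\det V$ is constant. If it were zero, we would have $\overline U=gU$ with $|g|=1$ and $g(x+\alpha)=\e(2\theta)g(x)$, contrary to Proposition \ref{facts}(i). So $V$ and $V^{-1}$ are in $L^2$, and $E\in\mathcal R$.

This proves the formula for the pure point projection. By Proposition \ref{duality} with $n=0$, the formula shows that (c) implies $N(S\setminus\mathcal R)=0$, and this in turn implies (a).
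\end{proof}

\section{Proof of Theorem \ref{amo}}\label{sec:amo}

Let $d=1$, $W=2\cos2\pi\theta$ and $v=2\lambda^{-1}\cos2\pi x$, so that $M_{\lambda,\alpha,\theta}=\lambda\wt H(\theta)$. The Lyapunov exponent of $M_{\lambda,\alpha,\theta}$ is at least $\ln\lambda>0$ at all energies \cite{Her}, so this operator has no absolutely continuous spectrum for almost every $\theta$ \cite{Pas}. By Theorem \ref{exact}, it suffices to prove that $N(\mathcal R)=1$ if \eqref{series} converges, and that $N(\mathcal R)=0$ if it diverges.

We use the following published results on the family $H(x)$. They hold for every irrational $\alpha$ and every $\lambda>1$.
\begin{enumerate}
\item The measure $N$ is absolutely continuous \cite{AD}.
\item The Lyapunov exponent of $(\alpha,A_E)$ vanishes on the spectrum \cite{BJ}.
\item For Lebesgue almost every $E$ with zero Lyapunov exponent, there is an analytic $B\colon\T\to\mathrm{SL}(2,\R)$ such that $B(x+\alpha)A_E(x)B(x)^{-1}\in\mathrm{SO}(2,\R)$ \cite[Theorem 1.2]{AFK}.
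\item The fibered rotation number $\rho=\rho(E)\in[0,1/2]$ is preserved by conjugations homotopic to a constant, and $N((-\infty,E])=1-2\rho(E)$ \cite{DelSou,Her}.
\end{enumerate}
Let $R_t$ be the rotation by the angle $2\pi t$. Multiplying $B$ by $R_{kx}$ with a suitable $k\in\Z$, we make it homotopic to a constant. Since $A_E$ is also homotopic to a constant, we obtain, for $N$-almost every $E$,
\beq\label{rot}
B(x+\alpha)A_E(x)B(x)^{-1}=R_{\varphi(x)},\qquad\int_\T\varphi\,dx=\rho,
\eeq
with $B$ and $\varphi\colon\T\to\R$ analytic. By (1) and (4), a property that holds for Lebesgue almost every $\rho$ holds for $N$-almost every $E$.

Let $p_n/q_n$ be the convergents of $\alpha$, and put
$$
d_n=|q_n\alpha-p_n|,\qquad t_n=\frac{\lambda^{-q_n}}{q_nd_n},\qquad\xi_n=|\sin2\pi q_n\rho|.
$$
Since $1/(2q_{n+1})<d_n<1/q_{n+1}$, the series \eqref{series} converges if and only if $\sum t_n$ does. We begin with a lemma of Borel--Cantelli type.

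\begin{lemma}\label{BC}
For almost every $\rho$, we have $\xi_n\ge1/q_n$ for all large $n$. If $\sum t_n<\infty$, then $\sum t_n^2/\xi_n^2<\infty$ for almost every $\rho$. If $\sum t_n=\infty$, then for almost every $\rho$ we have $\xi_n\le t_n$ infinitely often.
\end{lemma}

\begin{proof}
The measure of $\{\rho\in\T\colon\xi_n\le t\}$ is comparable to $\min(1,t)$. Since $q_{n+2}\ge2q_n$, we have $\sum1/q_n<\infty$, which gives the first claim. The second follows from $\int_\T\min(1,t_n^2/\xi_n^2)\,d\rho\le Ct_n$.

For the third, let $X_n=\{\rho\in\T\colon\xi_n\le t_n\}$. This set consists of $2q_n$ arcs and has period $1/(2q_n)$. For any arc $J$ we have $|J\cap X_m|\le(|J|+1/(2q_m))|X_m|$. Therefore
$$
|X_n\cap X_m|\le|X_n||X_m|+\frac{q_n}{q_m}|X_m|,\qquad n<m.
$$
As $\sum_{n<m}q_n/q_m\le C$, the variance of $\sum_{n\le M}\one_{X_n}$ is at most a constant times its mean. The mean tends to infinity, so Chebyshev's inequality gives $\sum_n\one_{X_n}=\infty$ almost everywhere.
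\end{proof}

Fix an energy for which \eqref{rot} and the conclusions of Lemma \ref{BC} hold. Let $\Pi_q$ be the operator that keeps the Fourier modes whose indices are nonzero multiples of $q$. It is a difference of two averaging operators, so its norm in $C(\T)$ is at most $2$. Put
$$
\varphi_k(x)=\sum_{j=0}^{k-1}\varphi(x+j\alpha),\qquad g_n=q_n\Pi_{q_n}\varphi,\qquad\nu_n=\frac{\lambda^{-q_n}}{2\pi\xi_n}.
$$
Although \eqref{rot} comes with no estimates, the resonant part $g_n$ of $\varphi$ can be computed. As in Chambers' formula, the reason is that the top Fourier coefficient of the trace of the transfer matrix is known exactly.

\begin{lemma}\label{resonant}
There are $c,C>0$ and real numbers $\gamma_n$ such that, for all large $n$,
\begin{gather}
\|\varphi_{q_n}-q_n\rho-g_n\|_\infty\le Cq_nd_n,\label{birk}\\
\|g_n-\nu_n\cos2\pi(q_nx+\gamma_n)\|_\infty\le e^{-cq_n}(\nu_n+d_n).\label{gn}
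\end{gather}
\end{lemma}

\begin{proof}
We omit the index $n$. Choose $h>0$ so that $B$ and $\varphi$ are bounded and holomorphic for $|\mathrm{Im}\,x|<2h$, and work in the strip $|\mathrm{Im}\,x|\le h$. There $g=O(qe^{-2\pi hq})$. We have $\sum_{j=0}^{q-1}\varphi(x+jp/q)=q\rho+g(x)$, and $|j\alpha-jp/q|\le d$ for $0\le j<q$. Hence $\varphi_q=q\rho+g+O(qd)$ in the strip, which proves \eqref{birk}. Since $qd\le1$, it also shows that $R_{\varphi_q}$ is bounded there, uniformly in $n$.

Let $T(x)=\tr\big(A_E(x+(q-1)\alpha)\cdots A_E(x)\big)$. By \eqref{rot} and the estimate $B(x+q\alpha)=B(x)+O(d)$,
$$
T(x)=\tr\big(B(x+q\alpha)^{-1}R_{\varphi_q(x)}B(x)\big)=2\cos2\pi(q\rho+g(x))+r(x),
$$
where $r=O(qd)$ in the strip. Consequently, $\Pi_qr=O(qde^{-2\pi hq})$ on the real line.

The function $T$ is a real trigonometric polynomial of degree $q$. Its extreme coefficients come from $\prod_{j=0}^{q-1}(E-v(x+j\alpha))$ and have modulus $\lambda^{-q}$. So $\Pi_qT=2\lambda^{-q}\cos2\pi(qx+\gamma)$ for some real $\gamma$. Expand $2\cos2\pi(q\rho+g)$ to first order in $g$ and apply $\Pi_q$. On the real line we get
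$$
2\lambda^{-q}\cos2\pi(qx+\gamma)=-4\pi\sin(2\pi q\rho)\,g(x)+O\big(\|g\|_\infty^2+qde^{-2\pi hq}\big).
$$
Divide by $4\pi\xi$, use $1/\xi\le q$ and $\|g\|_\infty=O(qe^{-2\pi hq})$, and absorb a sign into $\gamma$. This gives
$$
\|g-\nu\cos2\pi(qx+\gamma)\|_\infty\le Cq^2e^{-2\pi hq}(\|g\|_\infty+d).
$$
For large $n$ it follows first that $\|g\|_\infty\le2\nu+d$, and then that \eqref{gn} holds.
\end{proof}

\subsection*{The convergent case}
Write $\|t\|_\T=\mathrm{dist}(t,\Z)$. We claim that
\beq\label{L2}
\sum_{k\ne0}\frac{|\hat\varphi(k)|^2}{\|k\alpha\|_\T^2}<\infty.
\eeq
The terms with $\|k\alpha\|_\T\ge1/(2|k|)$ have a finite sum because $\varphi$ is analytic. By Legendre's theorem, each remaining $k$ has the form $jq_n$, with $\|k\alpha\|_\T=|j|d_n\ge d_n$. For a given $n$, such $k$ contribute at most $\|g_n\|_\infty^2/(q_nd_n)^2$. By \eqref{gn}, for large $n$ this is at most
$$
C\,\frac{\nu_n^2+d_n^2}{q_n^2d_n^2}\le C\Big(\frac{t_n^2}{\xi_n^2}+\frac1{q_n^2}\Big),
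$$
which is summable by Lemma \ref{BC}.

By \eqref{L2}, there is a real $\chi\in L^2(\T)$ with $\chi(x+\alpha)-\chi(x)=\varphi(x)-\rho$. The matrix function $R_{-\chi}B$ is bounded, has a bounded inverse, and conjugates $A_E$ to $R_\rho$. Thus $N(\mathcal R)=1$. (This conjugation has degree $0$, so in this half of the proof one could also conclude by \cite{JK}.)

\subsection*{The divergent case}
Suppose that $E\in\mathcal R$. An eigenvector of the constant matrix gives a measurable $U(x)\ne0$ and $\zeta\ne0$ with $A_E(x)U(x)=\zeta U(x+\alpha)$. Write $BU$ in a common eigenbasis of the rotations. One of the two coordinates, call it $z$, is not almost everywhere zero, and $\e(\pm\varphi(x))z(x)=\zeta z(x+\alpha)$. By Proposition \ref{facts}(i) applied to $|z|$, we have $|\zeta|=1$ and may assume that $|z|=1$. Translations are continuous in $L^2$, so
\beq\label{rigid}
\Big|\int_\T\e(\varphi_k(x))\,dx\Big|=\Big|\int_\T z(x+k\alpha)\overline{z(x)}\,dx\Big|\to1\quad\text{as }\|k\alpha\|_\T\to0.
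\eeq
We show that this classical necessary condition fails.

Let $n\to\infty$ along the indices with $\xi_n\le t_n$, and again omit $n$. The inequality $\xi\le t$ means that $qd\le2\pi\nu$. Also $\nu\le q\lambda^{-q}\to0$. By Lemma \ref{resonant},
$$
\|\varphi_q-q\rho\|_\infty\le C_1\nu,\qquad q|\hat\varphi(q)|=|\hat g(q)|=\frac\nu2(1+o(1)),
$$
with $C_1$ independent of $n$. Put
$$
\tau=\min\Big(\frac1{4C_1},\frac1{4\pi}\Big),\qquad j=\lfloor\tau/\nu\rfloor,\qquad k=jq,\qquad Y=\varphi_k-k\rho.
$$
Then $j\nu\to\tau$, $kd\le2\pi\tau\le1/2$, and $\|k\alpha\|_\T\le jd\le1/(2q)\to0$. The function $Y$ is a sum of $j$ translates of $\varphi_q-q\rho$, so it has mean zero and $\|Y\|_\infty\le1/4$. On the other hand, for large $n$,
$$
\|Y\|_2\ge|\hat Y(q)|=|\hat\varphi(q)|\,\frac{\sin\pi kd}{\sin\pi d}\ge\frac2\pi k|\hat\varphi(q)|=\frac{j\nu}\pi(1+o(1))\ge\frac\tau4.
$$
Since $|\sin\pi u|\ge2|u|$ for $|u|\le1/2$, we obtain
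$$
1-\Big|\int_\T\e(Y)\,dx\Big|^2=\iint_{\T^2}2\sin^2\pi\big(Y(x)-Y(x')\big)\,dx\,dx'\ge16\|Y\|_2^2\ge\tau^2.
$$
This contradicts \eqref{rigid}. Hence $N(\mathcal R)=0$, and Theorem \ref{amo} is proved. \qed

\end{document}
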